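\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{An Eyring--Kramers law for aperiodically forced\\ diffusions in any dimension}
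\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the escape of a small-noise diffusion in $\R^d$ from the basin of a
stable orbit. The drift may depend on time in an arbitrary way and need not be a
gradient. When the boundary of the basin is a $2$-normally hyperbolic
hypersurface, we determine the law of the exit time. Its rate is of
Eyring--Kramers type and is exact up to a factor $1+o(1)$, uniformly in the
forcing. The boundary need not contain a saddle or a periodic orbit, and optimal
paths may be degenerate. Two consequences have no counterpart for periodic
forcing. For quasi-periodic forcing with frequency vector $\omega$ and a
non-degenerate optimal path, the averaged Eyring--Kramers law holds uniformly in
the initial phase if and only if $\log(1/|k\cdot\omega|)=o(|k|^2)$. For an active
Brownian particle, the prefactor is not a power of the noise intensity $\sigma$:
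the mean transition time is $\exp\{S_*/\sigma^2+(c_*+o(1))/\sigma\}$, with an
explicit $c_*>0$.
\end{abstract}

{\small\noindent{\it } \\
2020 {\it Mathematics Subject Classification.} 60H10, 60F10 (primary), 37D10, 37B55 (secondary).\\
{\it Keywords and phrases.} Exit problem, Eyring--Kramers law, non-autonomous
diffusion, normal hyperbolicity, quasi-periodic forcing, active particle.}

\section{Introduction}

A metastable system under external forcing is commonly modelled by the equation
\begin{equation}\label{eq:sde}
 \mathrm dX_t=b(t,X_t)\dd t+\sigma\dd W_t,\qquad X_t\in\R^d,
\end{equation}
with small $\sigma$. The quantity of interest is the time $\tau$ needed to leave
the basin of a stable state. If $d=1$ and $b=-V_0'$, with a well at $a$ and a
barrier at $z$, the Eyring--Kramers law for the time to reach $z$ reads
\begin{equation}\label{eq:classical}
 \E[\tau]=\frac{\pi}{\sqrt{V_0''(a)|V_0''(z)|}}\,
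 \e^{2[V_0(z)-V_0(a)]/\sigma^2}\,[1+o(1)] .
\end{equation}
Large deviations give the exponent for very general drifts~\cite{FW}. The prefactor
is known for gradient systems~\cite{BEGK} and for non-reversible systems with a
Gibbs measure~\cite{LMS,LS}. Bouchet and Reygner~\cite{BR} predicted its form for
other autonomous drifts. Following work on non-characteristic
boundaries~\cite{LMN}, Nectoux~\cite{N} has recently proved their formula when
$b=-\nabla f+l$, where $f$ is a smooth double-well potential and $l\cdot\nabla f=0$.

Less is known when $b$ depends on time. For periodic forcing, formal rate formulas
were found by Lehmann, Reimann and H\"anggi~\cite{LRH1,LRH2} and by Maier and
Stein~\cite{MS01}. The exit location through a periodic orbit in the plane was
analysed by Day~\cite{D92} and by Berglund and Gentz~\cite{BG}. Our starting point
is Berglund's theorem~\cite{B}, which gives the prefactor for a one-dimensional
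double well forced periodically at a frequency lying in an exponentially small
window. For forcing that is not periodic, the results we know are either formal
\cite{GR,W} or at the logarithmic scale~\cite{AV}. Yet the forcing in applications
is often quasi-periodic, random or transient.

Such forcing removes the usual tools. There is no invariant measure, principal
eigenvalue or Poincar\'e map, and no saddle around which to expand. It is also
unreasonable to assume that optimal paths are non-degenerate at all times.

Our main result, Theorem~\ref{thm:main}, needs none of these. We assume that a
stable orbit attracts a region bounded by a hypersurface which repels at more than
twice the rate at which it is stretched. Then
\begin{equation}\label{eq:intro}
 \P_{s,x}\{\tau>T\}=\exp\Bigl\{-[1+o(1)]\int_s^T\rho(t)\dd t+o(1)\Bigr\}
\end{equation}
uniformly in $s$, $T$ and the forcing. The rate $\rho(t)$ is a Laplace integral over
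a small shell around the stable orbit, whose integrand is computed from
deterministic differential equations.

We then evaluate the rate for two kinds of aperiodic forcing.
\begin{enumerate}
\item With $N$ independent frequencies $\omega$ and a non-degenerate optimal path,
the averaged rate is asymptotic to $C_*\sigma^N\e^{-S_*/\sigma^2}$. Its inverse is
the mean exit time, uniformly in the initial phase, exactly when
$\log(1/|k\cdot\omega|)=o(|k|^2)$ (Theorem~\ref{thm:qp}).
\item An active Brownian particle is pushed in a direction which itself diffuses.
Woillez et al.~\cite{W} formally obtained its Arrhenius exponent. We prove that
the next term in $\log\E[\tau]$ has order $1/\sigma$, rather than
$\log(1/\sigma)$, and we compute it (Theorem~\ref{thm:abp}).
\end{enumerate}
Section~\ref{sec:results} states the results and ends with an outline of the
proofs, which occupy Sections~\ref{sec:local} to~\ref{sec:abp} and the appendix.

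\subsection*{Notations}
An \emph{orbit} is a solution of $\dot x=b(t,x)$. A \emph{path} $\gamma$ is a
locally $H^1$ curve. Its momentum is $p=\dot\gamma-b(t,\gamma)$ and its action is
$I(\gamma)=\frac12\int|p|^2\dd t$. It is an \emph{extremal} if $\dot p=-Db^\top p$.
The symbols $D,\nabla,\Delta$ act on $x$, and
$\cL=\partial_t+b\cdot\nabla+\frac{\sigma^2}2\Delta$. The positive constants $c,C$
may change from line to line. They, and all error terms as $\sigma\to0$, depend
only on the data in the hypotheses. We write $O(\sigma^\infty)$ for a quantity
smaller than every power of $\sigma$.

\section{Results}\label{sec:results}

\subsection{Set-up}

We work in a bounded smooth domain $G$, for instance a large ball, and make four
assumptions.

\begin{description}
\item[(H1) Drift.] $b$ and its $x$-derivatives up to order four are continuous and
bounded on $\R\times\R^d$. On $\partial G$, the outward normal component of $b$ is
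at most $-c$.

\item[(H2) Boundary.] There is a continuous function $\psi(t,x)$, bounded in $C^2$
with respect to $x$, such that in a fixed neighbourhood of $\bar G$ we have
$|\psi|+|\nabla\psi|\ge c$ and the sign of $\psi$ is constant along orbits. Put
\[
 \Sigma_t=\{x\in\bar G:\psi(t,x)=0\},\qquad D_t=\{x\in G:\psi(t,x)>0\}.
\]
For an orbit with $x_s\in\Sigma_s$, let $J_{t,s}$ be the linearised flow and
$n_t=\nabla\psi/|\nabla\psi|$ the unit normal at $x_t$. Set
$\lambda^\perp_{t,s}=n_t\cdot J_{t,s}n_s$ and
$\lambda^\parallel_{t,s}=\|J_{t,s}|_{n_s^\perp}\|$. There is $T_0$ such that for all
these orbits
\begin{equation}\label{eq:nh}
 \lambda^\perp_{s+T_0,s}\ge2\max\{1,\lambda^\parallel_{s+T_0,s}\}^2 .
\end{equation}

\item[(H3) Stable orbit.] There is an orbit $a(t)\in D_t$, at distance at least $c$
from $\partial D_t$, whose linearisation is uniformly exponentially stable. For
each $\eta>0$ there is $T(\eta)$ such that every orbit with $x_s\in\bar G$ and
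$\psi(s,x_s)\ge\eta$ satisfies $|x_t-a(t)|\le\eta$ for $t\ge s+T(\eta)$.

\item[(H4) $G$ is large enough.] There are $H$ and $T_H$ such that, for every $s$,
some path on $[s,s+T_H]$ joins $a$ to $\Sigma$ with action at most $H$, while every
path from $a$ to $\partial G$ has action at least $H+c$.
\end{description}
We study $\tau=\inf\{t\ge s:X_t\notin D_t\}$ under the law $\P_{s,x}$
of~\eqref{eq:sde} started from $X_s=x$. No modulus of continuity in $t$ is
required, and $b$ may depend on $\sigma$ as long as the data in (H1)--(H4) do not.

Condition~\eqref{eq:nh} is $2$-normal hyperbolicity, which is stable under small
perturbations~\cite{Fen}. It holds for the stable manifold of a hyperbolic saddle,
cycle or non-autonomous orbit with one unstable direction. It also allows
$\Sigma$ to carry degenerate equilibria, invariant tori or non-hyperbolic chaos.
The model of~\cite{B}, with a deterministic phase, satisfies (H1)--(H4) uniformly
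over all sufficiently small frequencies.

\subsection{The escape rate}

The rate is built from two local solutions of Hamilton--Jacobi equations.

\begin{prop}\label{prop:V}
There are $v>0$ and a function $V(t,x)$, of class $C^1$ in $t$ and uniformly convex
in $x$ with bounded second and third derivatives, whose minimum is $V(t,a(t))=0$.
On $\{V\le5v\}$, which stays away from $\partial D$,
\begin{equation}\label{eq:HJV}
 \partial_tV+b\cdot\nabla V+\tfrac12|\nabla V|^2=0 .
\end{equation}
The solutions of $\dot x=b+\nabla V$ in this set, called $V$-characteristics,
approach $a$ exponentially fast in backward time.
\end{prop}

\begin{prop}\label{prop:phi}
In a neighbourhood of $\Sigma_t$ of fixed size there is a function $\phi(t,x)$, of
class $C^1$ in $t$ and $C^2$ in $x$, with the sign of $\psi$, such that
$c\le|\nabla\phi|\le C$, $\nabla^2\phi$ is bounded and equicontinuous in $x$, and
\begin{equation}\label{eq:HJphi}
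 \partial_t\phi+b\cdot\nabla\phi=\tfrac12\phi\,|\nabla\phi|^2 .
\end{equation}
\end{prop}

The solutions of $\dot x=b-\phi\nabla\phi$ are called $\phi$-characteristics. Along
them $\dot\phi=-\frac12|\nabla\phi|^2\phi$, so they approach $\Sigma$ exponentially
fast. By~\eqref{eq:verif} below, $V$ is the least action needed to come from $a$,
and $\phi^2/2$ is the least action needed to reach $\Sigma$.

Define the core $\cA_t=\{V(t,\cdot)\le v\}$ and the shell
$\cC_t=\{2v\le V(t,\cdot)\le4v\}$. For $x\in\cC_t$, let $U(t,x)$ be the infimum of
the action over paths from $(t,x)$ which avoid $\cA$ and either reach $\partial D$
or converge to $\Sigma$. Put
\[
 S=V+U .
\]
Two amplitudes are attached to $(t,x)$. Let $x_s$ be the $V$-characteristic
through $(t,x)$ and let $f_V=\dv b+\frac12\Delta V$. The first amplitude is
\begin{equation}\label{eq:alpha}
 \alpha(t,x)=\sqrt{\det\nabla^2V(t,a(t))}\;
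 \exp\Bigl\{-\int_{-\infty}^t[f_V(s,x_s)-f_V(s,a(s))]\dd s\Bigr\}.
\end{equation}
Suppose next that $U(t,x)$ is attained by exactly one path $\gamma$, which is an
extremal and is a $\phi$-characteristic from some time $t_1$ on. Along $\gamma$,
solve backwards the Riccati equation
\begin{equation}\label{eq:ric}
 \dot P=P^2-Db^\top P-P\,Db+p\cdot D^2b,\qquad
 P(t_1)=\nabla^2(\phi^2/2)(t_1,\gamma_{t_1}).
\end{equation}
The second amplitude, which does not depend on $t_1$, is
\begin{equation}\label{eq:beta}
 \beta(t,x)=\frac{\sqrt{2/\pi}}{\phi(t_1,\gamma_{t_1})}
 \exp\Bigl\{-\frac12\int_t^{t_1}\tr P\dd s
 -\frac12\int_{t_1}^\infty(\phi\Delta\phi)(s,\gamma_s)\dd s\Bigr\}.
\end{equation}
Where this definition fails, or gives a value above $1/\sigma$, we put $\beta=0$.
We shall prove that such points do not matter. Finally, let $w$ be the probability
density on $(2v,4v)$ proportional to $\exp\{-1/((z-2v)(4v-z))\}$. The \emph{escape
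rate} is
\begin{equation}\label{eq:rho}
 \rho(t)=\frac{\sigma}{(2\pi\sigma^2)^{d/2}}\int_{\cC_t}
 \tfrac12|\nabla V|^2\,w(V)\,\alpha\beta\,\e^{-S/\sigma^2}\dd x,
 \qquad \Lambda(s,T)=\int_s^T\rho(t)\dd t .
\end{equation}
The weight $\frac12|\nabla V|^2w(V)$ has time integral one along each
$V$-characteristic crossing the shell. Thus each escape is counted once, at the
time when it leaves the vicinity of $a$.

\subsection{Main result: law of the exit time}

\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H4)}. Uniformly in $s\le T$ and in $x\in D_s$ at distance at least
$c$ from $\partial D_s$,
\begin{equation}\label{eq:main}
 \bigl|\log\P_{s,x}\{\tau>T\}+\Lambda(s,T)\bigr|\le o(1)\,[1+\Lambda(s,T)] .
\end{equation}
Suppose that {\rm(H3)} also holds, with $-\psi$ in place of $\psi$, for a second
orbit $a_+$. Let $\mathcal B$ be a closed space-time set whose sections contain
the ball $B(a_+(t),c)$ and lie at distance at least $c$ from $D_t$. Then the first
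time $\tau_+$ at which $X$ enters $\mathcal B$ or leaves $G$
satisfies~\eqref{eq:main} with $\Lambda/2$ in place of $\Lambda$.
\end{theorem}

Birkhoff's theorem gives the following consequence at once.

\begin{cor}
Let $(b,a,\psi)$ be stationary and ergodic in time, and satisfy {\rm(H1)--(H4)} with
deterministic data. For almost every realisation of the forcing, the upper and
lower limits of $-T^{-1}\log\P_{0,a(0)}\{\tau>T\}$ as $T\to\infty$ both equal
$[1+o(1)]\,\E[\rho(0)]$.
\end{cor}

\subsection{Quasi-periodic forcing}

Let $\theta\in\T^N=\R^N/\Z^N$ and let $\omega\in\R^N$ be rationally independent.
Suppose that $b,a,\psi$ depend on time through $\theta+\omega t$, with $b,a$ smooth
and $\psi$ of class $C^2$ in all variables, and that (H1)--(H4) hold uniformly in
$\theta$. At time $0$, the quantities $V,S,\alpha,\beta$ are functions of
$(\theta,x)$ and $\rho$ is a function of $\theta$. Let $S_*$ be the minimum of $S$
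and put $\bar\rho=\int_{\T^N}\rho\dd\theta$. In this subsection we add the usual
transversality condition.
\begin{description}
\item[(ND)] The set $\{S=S_*\}$ is a single arc $\Gamma=\{(\theta_*+\omega t,\gamma_t)\}$
of a $V$-characteristic crossing the shell, and the Hessian of $S$ in $(\theta,x)$
has rank $N+d-1$ along $\Gamma$.
\end{description}
We show in Section~\ref{sec:qp} that $S$ is always $C^2$ near its minima. Write
$\det'$ for the product of the non-zero eigenvalues, and $\P^\theta$ for the law of
the process started from $a(0)$ with phase $\theta$.

\begin{theorem}\label{thm:qp}
Under {\rm(ND)} we have $\bar\rho=[1+o(1)]\,C_*\sigma^N\e^{-S_*/\sigma^2}$, where
$C_*$ is the arc-length integral
\[
 C_*=(2\pi)^{(N-1)/2}\int_\Gamma
 \frac{|\nabla V|^2\,w(V)\,\alpha\beta}{2\sqrt{\det'\operatorname{Hess}S}} .
\]
Moreover, the following statements are equivalent.
\begin{enumerate}
\item[(a)] $\log(1/|k\cdot\omega|)=o(|k|^2)$ as $|k|\to\infty$ in $\Z^N$.
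\item[(b)] For every $t>0$, $\P^\theta\{\bar\rho\,\tau>t\}\to\e^{-t}$ as $\sigma\to0$,
uniformly in $\theta$.
\item[(c)] $\E^\theta[\tau]=[1+o(1)]\,C_*^{-1}\sigma^{-N}\e^{S_*/\sigma^2}$ uniformly
in $\theta$.
\end{enumerate}
\end{theorem}

Condition (a) is automatic for autonomous and periodic drifts ($N=0,1$). For
$N\ge2$ it holds for almost every $\omega$ and fails on a residual set.

\subsection{Active Brownian particles}

Let $F$ be an autonomous field on $\R^2$ satisfying (H1). Assume that each orbit in
$\bar G$ converges to one of two hyperbolic sinks $x_\pm$, or to a hyperbolic saddle
$x_0$ whose unstable branches lead to $x_-$ and $x_+$. Assume (H4) with $a=x_-$.
Consider
\begin{equation}\label{eq:abp}
 \mathrm dX_t=[F(X_t)+\kappa\,e(\theta_t)]\dd t+\sigma\dd W_t,\qquad
 \mathrm d\theta_t=\varrho\dd B_t,\qquad e(\theta)=(\cos\theta,\sin\theta),
\end{equation}
with $X_0=x_-$, $\theta_0$ uniform, and $\theta_0,B,W$ independent. Fix small closed
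balls $\cN_\pm,\cN_0$ around the three equilibria. Let $\tau_+$ be the first time
at which $X$ enters $\cN_+$ or leaves $G$.

Let $\cX$ be the set of paths on $\R$ which lie in $\cN_-$ for all sufficiently
negative times and in $\cN_0$ for all sufficiently large times. Define
\[
 S_*=\inf_{\gamma\in\cX}\frac12\int_\R\bigl(|\dot\gamma-F(\gamma)|-\kappa\bigr)_+^2\dd t,
 \qquad
 c_*=\frac{\varrho\sqrt\kappa}2\,\inf_{\gamma\in\cM}\int_\R
 \bigl(|\dot\gamma-F(\gamma)|-\kappa\bigr)_+^{1/2}\dd t,
\]
where $\cM$ is the set of minimisers of the first problem.

\begin{theorem}\label{thm:abp}
Fix $\varrho>0$ and a sufficiently small $\kappa>0$. Then $\cM$ is not empty,
$0<c_*<\infty$, and
\[
 \log\E[\tau_+]=\frac{S_*}{\sigma^2}+\frac{c_*+o(1)}{\sigma} .
\]
The same expansion holds in probability for $\log\tau_+$.
\end{theorem}

\subsection{Discussion}

In the setting of~\eqref{eq:classical}, on the side of the shell facing $z$, we find
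$V=2[V_0-V_0(a)]$, $\alpha=\sqrt{2V_0''(a)}$ and
$\beta=\sqrt{|V_0''(z)|/\pi}\,/|V_0'(x)|$, while $S$ is constant. Thus $1/\rho$
reduces to~\eqref{eq:classical}.

The exponent $2$ in~\eqref{eq:nh} is what makes $\phi$ twice differentiable. Some
condition on the boundary is to be expected, since formal computations give
anomalous prefactors for escape over a source~\cite{MS92}. We do not treat fractal
basin boundaries, degenerate noise, or attractors other than a single orbit. We
also give no rate for the $o(1)$ in~\eqref{eq:main}.

\subsection{Outline of the proof}

Section~\ref{sec:local} constructs an exact solution of the forward equation near
$a$ and computes the probability of reaching $\Sigma$ from nearby points. The
Feynman--Kac treatment of the prefactor and the conditioning near a characteristic
boundary follow ideas of Day~\cite{D87,D92}. The error-function ansatz behind
\eqref{eq:HJphi} is classical; see~\cite{BLM} for a sharp version at a saddle.

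Section~\ref{sec:paths} replaces the non-degeneracy assumption. If a point of the
shell nearly minimises $S$ over a bounded time window, then $U$ has a unique,
uniformly non-degenerate minimiser there. The reason is that a minimising path has
no interior conjugate point, as in~\cite{DD}, and this fact has a quantitative form
for approximate minimisers. Any remaining degeneracy stays inside the
integral~\eqref{eq:rho}.

Section~\ref{sec:committor} deduces sharp asymptotics for the committor on the
shell. Section~\ref{sec:proof} pairs the forward solution with the survival
probability, which gives a scalar differential equation and proves
Theorem~\ref{thm:main}. Sections~\ref{sec:qp} and~\ref{sec:abp} prove the other two
theorems, and the appendix proves Proposition~\ref{prop:phi}.

\section{Local estimates}\label{sec:local}

\subsection{The stable orbit}

We use the Hadamard--Perron theorem (see \cite[Theorem~6.2.8]{KH}, applied to
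time-one maps). It states that if a linear system with an exponential dichotomy is
perturbed by a term with small Lipschitz constant, then it has global stable and
unstable manifolds. These are graphs, Lipschitz-close to the linear ones and as
smooth as the perturbation, with uniform bounds. The smoothness extends to
parameters.

\begin{proof}[Proof of Proposition~\ref{prop:V}]
Let $y=x-a(t)$ and $A(t)=Db(t,a(t))$, and let $J^a_{t,s}$ be the propagator of $A$.
Cut off the nonlinear part of $b$ at $a$ between $|y|=r$ and $|y|=2r$. The new drift
$\tilde b$ satisfies $D\tilde b=A+O(r)$ and $D^2\tilde b=O(1)$. The system
$\dot y=Ay+p$, $\dot p=-A^\top p$ has an exponential dichotomy, with stable space
$p=0$ and unstable space $y=Q(t)p$, where
$Q(t)=\int_{-\infty}^tJ^a_{t,s}(J^a_{t,s})^\top\dd s$.

The nonlinear term in the equation for extremals of $\tilde b$ has Lipschitz
constant $O(r)$ once it is also cut off at $|p|=Cr$. For small $r$, the unstable
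manifold is therefore a $C^2$ graph over $y$ with slope $Q^{-1}+O(r)$, on which the
cut-off in $p$ is inactive. It is Lagrangian, since its tangent vectors contract in
backward time. Write it as $p=\nabla V$ with $V(t,a(t))=0$. Invariance
gives~\eqref{eq:HJV} on all of $\R^d$ with $\tilde b$ in place of $b$. It remains to
take $v$ so small that $\tilde b=b$ on $\{V\le5v\}$.
\end{proof}

\begin{lemma}\label{lem:mu}
Given $s$, the forward equation with drift $\tilde b$ has a solution
$\mu_t=(2\pi\sigma^2)^{-d/2}g\,\e^{-V/\sigma^2}$ of mass one such that, for all
$t\ge s$, we have $|\nabla\log g|\le C$, and $g=[1+o(1)]\alpha$ on $\{V\le5v\}$.
\end{lemma}

\begin{proof}
Start at time $s-1/\sigma$ with constant $g$. By~\eqref{eq:HJV}, the forward
equation reads
\[
 \partial_tg+(\tilde b+\nabla V)\cdot\nabla g+f_Vg=\tfrac{\sigma^2}2\Delta g ,
\]
with $f_V$ now computed from $\tilde b$. Hence
$g(t,x)=\E[g(t-n,Y_{t-n})\exp\{-\int_{t-n}^tf_V(r,Y_r)\dd r\}]$, where $Y$ runs
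backwards in time from $Y_t=x$ along $\tilde b+\nabla V$, with noise intensity
$\sigma$. This field has derivative $A+Q^{-1}+O(r)$, and $A+Q^{-1}$ has the
uniformly expanding propagator $Q(t)(J^a_{t,s})^{-\top}Q(s)^{-1}$. Two copies of $Y$
with the same noise therefore approach each other exponentially fast. As $f_V$ is
Lipschitz, going back to the initial time gives $|\nabla\log g|\le C$.

For fixed $n$, $Y$ converges to the characteristic $x_r$, with uniform exponential
moments. Thus
\[
 \log g(t,x)=\log g(t-n,a(t-n))-\int_{t-n}^tf_V(r,x_r)\dd r+O(\e^{-cn})+o(1).
\]
Subtracting the same identity for $x=a(t)$ and letting $n\to\infty$ gives the
exponential in~\eqref{eq:alpha}. Laplace's method applied to $\int\mu_t=1$ gives the
determinant.
\end{proof}

\subsection{Return to the core}

We shall often use the following \emph{barrier estimate}. Let $f$ have bounded
first and second $x$-derivatives and satisfy $\partial_tf+b\cdot\nabla f\le-c$ in
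some region. During a time $\sigma^{-8}$, the probability that $f(t,X_t)$ increases
by a fixed amount while $X$ stays in that region is at most $\e^{-c/\sigma^2}$.
Indeed, the martingale part would have to oscillate by a fixed amount in some unit
interval, and its quadratic variation there is $O(\sigma^2)$.

Let $G_j=\{x\in G:\dist(x,\partial G)>jr_0\}$. We fix $r_0$ and $c_0<1$ so small that:
\begin{itemize}
\item $b$ points strictly inwards throughout $G\setminus G_5$, and
$\{V\le5v\}\subset G_5$;
\item every path from $a$ which leaves $G_4$ has action at least $H+c_0$;
\item leaving $G_1$ from $\bar G_2$ costs action at least $c_0$, and has probability
at most $\e^{-c_0/\sigma^2}$ within time $\sigma^{-8}$, even if the drift is
slightly changed.
\end{itemize}
Then we fix $\ell$, small compared with $r_0$ and $c_0$. The \emph{collar} is
$\{x\in G_1:|\phi|\le\ell\}$, and sets such as $\{\phi=\ell/2\}$ are understood as
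subsets of it. In the rest of $G_1$ we have $|\psi|\ge c$.

Along any path in the domain of $V$ or of $\phi$ respectively,
\begin{equation}\label{eq:verif}
 \frac{\mathrm d}{\mathrm dt}V=\tfrac12|p|^2-\tfrac12|p-\nabla V|^2,\qquad
 \frac{\mathrm d}{\mathrm dt}\frac{\phi^2}2=-\tfrac12|p|^2+\tfrac12|p+\phi\nabla\phi|^2 .
\end{equation}
From a point of the collar in $D\cap G_2$, the least action needed to reach or
approach $\partial D$ is thus $\phi^2/2$, and only the $\phi$-characteristic attains
it. Both kinds of characteristics are extremals.

Let $\zeta$ be the first time at which $X$ is in $\cA\cup\partial D$. Define
\[
 q(t,x)=\P_{t,x}\{\zeta=\tau\},\qquad K=\sigma^{-7}.
\]
We call $q$ the committor, and regard the process as killed at time $\tau$.

\begin{lemma}\label{lem:mix}
The following hold uniformly in $t\ge s$ and $x\in D_t$.
\begin{enumerate}
\item[(i)] $\P_{t,x}\{\zeta>t+K\}\le2^{-\sigma^{-3}}$.
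\item[(ii)] At time $t'=t+2\sigma^{-3}$, the law of the killed process is within $o(1)$,
in total variation, of a mixture of $\mu_{t'}$ and the cemetery state.
\item[(iii)] Two copies can be coupled so that, at time $t+K$, they are both alive
and distinct with probability at most $2^{-\sigma^{-3}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
With probability $1-o(1)$, the process is killed or enters $G_2$ within a bounded
time, and then stays in $G_1$ for a time $\sigma^{-8}$. In the collar,
\eqref{eq:HJphi} gives
\begin{equation}\label{eq:log}
 \cL\log(\phi^2+\sigma^2)
 =|\nabla\phi|^2\frac{\phi^4+\sigma^4}{(\phi^2+\sigma^2)^2}+O(\sigma)\ge c .
\end{equation}
The collar is therefore left in mean time $O(\log\sigma^{-1})$. Afterwards, by (H3),
a surviving process reaches $\cA$ in bounded time with probability $1-o(1)$. Hence
$\P\{\zeta>t+\sigma^{-3}\}=o(1)$, and iteration gives (i).

From $\cA$, the barrier estimate keeps the process in $\{V<2v\}$, where
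$b=\tilde b$. Two solutions with drift $\tilde b$ and the same noise converge
exponentially fast. By Girsanov's theorem, the laws started from $y$ and $y'$ differ
after unit time by at most $C|y-y'|/\sigma$. This proves (ii). In (ii) we may use the
same sample of $\mu_{t'}$ for two copies, and iteration gives (iii).
\end{proof}

\subsection{The collar}

In the collar, we define $\beta$ by~\eqref{eq:beta} with $t_1=t$.

\begin{lemma}\label{lem:collar}
Uniformly for $y\in\bar G_2$ with $\phi(t,y)=\ell/2$,
\[
 q(t,y)=[1+o(1)]\,\sigma\beta(t,y)\,\e^{-\ell^2/8\sigma^2}.
\]
\end{lemma}

\begin{proof}
Let $\bar\Phi$ be the standard Gaussian tail. Put $h=2\bar\Phi(\phi/\sigma)$ and
$m=-\sigma(\bar\Phi'/\bar\Phi)(\phi/\sigma)$. For $\phi\ge0$ we have
$\max\{\phi,c\sigma\}\le m\le\phi+\sigma$, and~\eqref{eq:HJphi} gives
$\cL h=-\frac12m\,\Delta\phi\,h$. Stop the process when it hits $\Sigma$ or leaves the
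collar, and let $q_0$ be the probability of the first alternative. Since $h=1$ on
$\Sigma$, Girsanov's theorem gives
\begin{equation}\label{eq:q0}
 q_0(t,y)=h(t,y)\,\hat\E\Bigl[\exp\Bigl\{-\frac12\int m\Delta\phi\Bigr\};
 \text{ stopped on }\Sigma\Bigr],
\end{equation}
where the drift under $\hat\P$ is $b-m\nabla\phi$.

Under $\hat\P$, the drift of $\phi(r,X_r)$ is
$(\frac12\phi-m)|\nabla\phi|^2+O(\sigma^2)\le-cm$. Thus there is $c_1>0$ such that,
for each fixed $\lambda>0$ and small $\sigma$, the process
$\exp\{\lambda\phi+c_1\lambda\int m\}$ is a supermartingale. This has three
consequences. First, $\int m$ has bounded exponential moments of every order, so
$q_0\le Ch$ throughout the collar. Second, the level $\ell$ is reached with
probability $o(1)$, as $\lambda$ is arbitrary. Third, the duration is at most
$C\sigma^{-1}\int m$, so $G_1$ is left with probability $o(1)$.

On $[t,t+n]$ the process converges under $\hat\P$ to the $\phi$-characteristic, and
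$m=\phi+O(\sigma)$. At time $t+n$ we then have $\phi\le\e^{-cn}+o(1)$. By the same
supermartingale, the rest of the integral in~\eqref{eq:q0} changes the expectation
by $O(\e^{-cn})+o(1)$. Since
$h=[1+o(1)]\sqrt{2/\pi}\,\sigma\phi^{-1}\e^{-\phi^2/2\sigma^2}$, the claim holds for
$q_0$.

For $q$ we must add the paths which reach the level $\ell$ and exit later. Those
which leave $G_1$ or have $\zeta>t+K$ contribute $O(\e^{-c_0/\sigma^2})$, which is
negligible. The others must return from the level $\ell$ to the level $\ell/2$. By the
barrier estimate for $-\phi$, the mean number of such returns is
$O(\e^{-c/\sigma^2})$. Each succeeds with probability at most
$C\sigma\e^{-\ell^2/8\sigma^2}$.
\end{proof}

\section{Optimal paths}\label{sec:paths}

By (H3) and Gronwall's inequality, there is $L_0$ with the following property. A
path which spends a time interval of length $L_0$ in $D\cap G_1$, outside
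$\{V\le v/2\}\cup\{\phi\le\ell/4\}$, has action above $H+1$. Put $L=L_0+1$. For a large
fixed $L_1$, define
\[
 \bar S(t)=\inf_{V(t,x)=3v}S(t,x),\qquad S_-(t)=\inf_{|t'-t|\le L_1}\bar S(t').
\]
Consider a path on $[s_1,s_2]$ from a point with $V\le3v$ to $\partial D$. Cut it at
its last visit to $\{V=3v\}$ before it exits. By~\eqref{eq:verif},
\begin{equation}\label{eq:cut}
 V(s_1,\gamma_{s_1})+I(\gamma)\ge\bar S(t')\qquad
 \text{at the time $t'\in[s_1,s_2]$ of this visit}.
\end{equation}
In particular, $3v\le S_-\le H$ by (H4).

Fix $t$. For $\gamma\in H^1([t-1,t+L])$ starting in $\{V<5v\}$ and ending in
$G_2\cap\{|\phi|<\ell\}$, let
\[
 \cJ(\gamma)=V(t-1,\gamma_{t-1})+I(\gamma)+\tfrac12\phi(t+L,\gamma_{t+L})^2 .
\]
Prolong $\gamma$ by a $V$-characteristic in the past and a $\phi$-characteristic in the
future. If $L_1$ is large enough, \eqref{eq:cut} gives
\begin{equation}\label{eq:Jlow}
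 \cJ\ge S_-(t)\qquad\text{on the whole domain of }\cJ .
\end{equation}
We call $\gamma$ \emph{admissible for} $x\in\cC_t$ if on $[t-1,t]$ it is the
$V$-characteristic through $(t,x)$, and if it ends in
$G_{5/2}\cap\{0<\phi\le2\ell/3\}$. Let $\bar\gamma$ be the extremal which continues
this characteristic up to time $t+L$.

\begin{lemma}\label{lem:stab}
There is $\epsilon_0>0$ such that every admissible $\gamma$ with
$\cJ(\gamma)\le S_-(t)+\epsilon$, where $\epsilon\le\epsilon_0$, has these properties.
\begin{enumerate}
\item[(i)] From time $t$ until it exits $D$, the path stays in
$G_4\cap\{V>3v/2\}$. Hence $S(t,x)\le\cJ(\gamma)$.
\item[(ii)] $\|\gamma-\bar\gamma\|_{H^1}\le C\sqrt\epsilon$.
\item[(iii)] $\cJ''(\gamma)(h,h)\ge c\|h\|_{H^1}^2$ whenever $h$ vanishes on $[t-1,t]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Leaving $G_4$ would give $\cJ\ge H+c_0$. If the path descended to $V=3v/2$, it
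would have to climb back to the level $3v$. Since $V(t,x)\ge2v$, \eqref{eq:cut} would
give $\cJ\ge S_-(t)+v/2$.

(ii) In an $H^1$-ball of fixed radius around $\gamma$, the functional $\cJ$ is
defined and has a bounded, uniformly continuous second derivative. Together
with~\eqref{eq:Jlow}, Taylor's formula gives
\begin{equation}\label{eq:taylor}
 \|\cJ'(\gamma)\|\le C\sqrt\epsilon,\qquad \cJ''(\gamma)\ge-\eta,
\end{equation}
where $\eta>0$ is as small as we wish if $\epsilon_0$ is small. For $k$ vanishing at
both ends, $\cJ'(\gamma)k=\int p\cdot(\dot k-Db\,k)$. Therefore
\[
 p_s+\int_{t-1}^sDb^\top p\dd r=p_0+r_s,\qquad\|r\|_{L^2}\le C\sqrt\epsilon,
\]
for some constant $p_0$. On $[t-1,t]$ the left-hand side equals $p_{t-1}$, so
$p_0=p_{t-1}+O(\sqrt\epsilon)$. The extremal $\bar\gamma$ satisfies the same equation
with right-hand side $p_{t-1}$. Gronwall's inequality gives (ii).

(iii) Suppose that $h=0$ on $[t-1,t]$, $\|h\|_{H^1}=1$ and $\cJ''(h,h)\le\eta$. The
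Cauchy--Schwarz inequality for the non-negative form $\cJ''+\eta$ gives
$|\cJ''(h,k)|\le C\sqrt\eta\,\|k\|_{H^1}$ for all $k$. Put $h_1=\dot h-Db\,h$. As in
(ii), the function
\[
 h_1(s)+\int_{t-1}^s[Db^\top h_1+(p\cdot D^2b)h]\dd r
\]
is within $C\sqrt\eta$ of a constant in $L^2$. It vanishes on $[t-1,t]$, so the
constant is $O(\sqrt\eta)$. Gronwall's inequality gives $\|h\|_{H^1}\le C\sqrt\eta$,
which is false for a small fixed $\eta$.
\end{proof}

For a small fixed $\delta>0$, we call a point $(t,x)$ of the shell \emph{good} if
$S(t,x)\le S_-(t)+\delta$.

\begin{prop}\label{prop:good}
We have $S\ge S_-$ on the shell. At a good point, $U$ is attained by a unique path
$\gamma^0$. This path is an extremal, reaches $\{\phi=\ell/2\}$ by time $t+L_0$, and
is a $\phi$-characteristic once it enters the collar. Moreover, $c\le\beta\le C$.

In a tube around $\gamma^0|_{[t,t+L]}$, whose radius $r_1$ does not depend on $\delta$,
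the equation
\[
 \partial_s\tilde U+b\cdot\nabla\tilde U=\tfrac12|\nabla\tilde U|^2
\]
has a solution with bounded, equicontinuous Hessian. It equals $\phi^2/2$ where
$\phi\le3\ell/4$, and $\tilde U(t,x)=U(t,x)$. Along $\gamma^0$ we have
$\nabla\tilde U=-p$ and $\nabla^2\tilde U=P$.
\end{prop}

\begin{proof}
Take a minimising sequence at a good point. Its paths stay in $G_4$, so they reach
$\{\phi=\ell/2\}$ by time $t+L_0$. Replacing what follows by the $\phi$-characteristic
does not increase the action. We obtain admissible paths with $\cJ\to S(t,x)$. A
weak limit $\gamma^0$ is admissible, and $\cJ(\gamma^0)=S(t,x)$ by lower
semicontinuity and Lemma~\ref{lem:stab}(i). In particular $S\ge S_-$. By the same
lemma, $\gamma^0$ is a local minimum of $\cJ$ among admissible paths, hence an
extremal.

By~\eqref{eq:verif}, every optimal path follows the $\phi$-characteristic after
entering the collar, and so is admissible. Two optimal paths are
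$O(\sqrt\delta)$-close by Lemma~\ref{lem:stab}(ii). By (iii), $\cJ$ is strictly convex
on the segment between them, so they coincide.

For each $s\in[t,t+L]$, the second variation on $[s,t+L]$ is uniformly coercive on
$\{h(s)=0\}$, by (iii). Its minimum under the constraint $h(s)=y$ is thus a uniformly
bounded quadratic form in $y$. The matrix of this form is the solution $P(s)$
of~\eqref{eq:ric}, which gives the bounds on $\beta$. Finally, transport the graph
$p=-\nabla(\phi^2/2)$ backwards from time $t+L$ along extremals. Since $P$ is bounded,
the inverse function theorem shows that it remains a graph over a tube of fixed
radius. The method of characteristics gives $\tilde U$.
\end{proof}

We take $r_1$ so small that the tube lies in $G_3\cap\{V>v\}$. Then we fix $\delta$ with
$4\delta<\min\{c_0,\epsilon_0\}$ and $\sqrt\delta$ small compared with $r_1$. The next
lemma says that the good points account for the whole rate.

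\begin{lemma}\label{lem:count}
For every $t_0$ we have $\Lambda(t_0-C,t_0+C)\ge\sigma^C\e^{-\bar S(t_0)/\sigma^2}$.
\end{lemma}

\begin{proof}
Since $S_-\le H$, we may assume $\bar S(t_0)\le H+1$. If $\bar S(t')<\bar S(t_0)-\delta/2$
for some $t'$ with $|t'-t_0|\le L_1+1$, replace $t_0$ by $t'$. This stops after at most
$2(H+1)/\delta$ steps. Now choose $x_0$ with $V(t_0,x_0)=3v$ and
$S(t_0,x_0)\le\bar S(t_0)+\sigma^2$. This point is good. Modifying the first unit of
time of its optimal path shows that $S\le\bar S(t_0)+C\sigma^2$ within distance
$\sigma^2$ of $(t_0,x_0)$. All these points are good, and integrating over them
in~\eqref{eq:rho} gives the claim.
\end{proof}

\section{Estimating the committor}\label{sec:committor}

On a bounded time interval, $X$ is a Lipschitz function of $\sigma W$ in the supremum
norm, uniformly in $b$. Schilder's theorem \cite[Chapter~3]{FW} thus has the
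following uniform consequence. For each $\eta>0$, small $\sigma$, and all
$z\le H+1$,
\begin{equation}\label{eq:ld}
 \P_{t,x}\{X\text{ is not $\eta$-close on $[t,t+L]$ to a path from $x$ with }I\le z\}
 \le\e^{-(z-\eta)/\sigma^2}.
\end{equation}

\begin{prop}\label{prop:q}
Uniformly on the shell,
\begin{align*}
 q\,\e^{-V/\sigma^2}&=[1+o(1)]\,\sigma\beta\,\e^{-S/\sigma^2}&&\text{at good points},\\
 q\,\e^{-V/\sigma^2}&\le\e^{-(S_-+\delta/2)/\sigma^2}&&\text{at all other points}.
\end{align*}
\end{prop}

\begin{proof}
Write $V=V(t,x)$ and $S_-=S_-(t)$. Let $\zeta_1$ be the first time at which $X$ meets
$\cA$, $\{\phi=\ell/2\}$ or $\partial G_3$. Meeting $\cA$ first contributes nothing to
$q$. If $\zeta_1>t+L_0$, or if $X$ meets $\partial G_3$ first, every nearby path has
action at least $H+c_0-V$. By~\eqref{eq:ld}, these events have probability at most
$\e^{-(S_-+2\delta-V)/\sigma^2}$. There remains the event $\Omega$ that
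$\zeta_1\le t+L_0$ and $\phi(\zeta_1,X_{\zeta_1})=\ell/2$. On it,
Lemma~\ref{lem:collar} gives $q(\zeta_1,X_{\zeta_1})$.

Let $\epsilon\in\{\delta,2\delta\}$, and apply~\eqref{eq:ld} with small $\eta$ and
\[
 z=S_-+\epsilon-V-\ell^2/8-\delta/8 .
\]
The exceptional event contributes at most $\e^{-(S_-+\epsilon-\delta/4-V)/\sigma^2}$
to $\E[q(\zeta_1,X_{\zeta_1});\Omega]$. On the rest of $\Omega$, take the approximating
path up to time $\zeta_1$ and continue it by the $\phi$-characteristic. This gives an
admissible path with $\cJ\le V+z+\ell^2/8+C\eta<S_-+\epsilon$.

If $(t,x)$ is not good, take $\epsilon=\delta$. By Lemma~\ref{lem:stab}(i) there is no
such path, and the second claim follows.

If $(t,x)$ is good, take $\epsilon=2\delta$. The discarded terms are exponentially
small compared with $\e^{-U/\sigma^2}$. By Lemma~\ref{lem:stab}(ii), we may restrict
$\Omega$ to the event $\Omega'$ that $X$ stays in the tube around $\gamma^0$ until
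$\zeta_1$. We may also allow $\zeta_1\le t+L$ in $\Omega'$. Since
$\cL\e^{-\tilde U/\sigma^2}=-\frac12\Delta\tilde U\,\e^{-\tilde U/\sigma^2}$,
Girsanov's theorem and Lemma~\ref{lem:collar} give
\[
 \E[q(\zeta_1,X_{\zeta_1});\Omega']=[1+o(1)]\,\sigma\,\e^{-U(t,x)/\sigma^2}\,
 \hat\E\Bigl[\beta(\zeta_1,X_{\zeta_1})
 \exp\Bigl\{-\frac12\int_t^{\zeta_1}\Delta\tilde U\Bigr\};\Omega'\Bigr],
\]
where the drift under $\hat\P$ is $b-\nabla\tilde U$. Under $\hat\P$ the process
converges to $\gamma^0$, which crosses $\{\phi=\ell/2\}$ transversally. The integrand is
bounded and equicontinuous, so the last expectation is $\beta(t,x)+o(1)$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

First fix $s<T$ with $\Lambda(s,T)\le1$ and $T-s>2K$. For $s\le t\le T-2K$, put
\[
 u(t,x)=\P_{t,x}\{\tau>T\},\qquad R(t)=\sup_{t\le t'\le t+2K}\e^{-S_-(t')/\sigma^2}.
\]
Then $\e^{-H/\sigma^2}\le R\le\e^{-3v/\sigma^2}$. By Lemma~\ref{lem:count},
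$R(t)\le\sigma^{-C}\Lambda(t-3K,t+3K)$. We integrate this over $[s+3K,T-3K]$ and use
$R\le1$ elsewhere, which gives
\begin{equation}\label{eq:intR}
 \int_s^{T-2K}R(t)\dd t\le\sigma^{-C}.
\end{equation}

\medskip\noindent\emph{Step 1: the shape of $u$.}
Write $\cE=\e^{(2v-c)/\sigma^2}R(t)$, with $c$ small. During $[t,t+2K]$,
Proposition~\ref{prop:q} gives $q\le\e^{2v/\sigma^2}R(t)$ on $\{V=2v\}$. By the barrier
estimate, the mean number of passages from $\cA$ to this level is
$O(\e^{-c/\sigma^2})$. A process started in $\cA$ after time $t$ therefore dies before
time $t+2K$ with probability $O(\cE)$.

Let $t\le t'\le t+K$ and $y\in\cA_{t'}$. Couple the processes started from $(t,a(t))$ and
$(t',y)$ during $[t+K,t+2K]$, as in Lemma~\ref{lem:mix}(iii). This gives
$u(t',y)=u(t,a(t))+O(\cE)$. The strong Markov property at $\zeta$ and
Lemma~\ref{lem:mix}(i) now yield
\begin{equation}\label{eq:shape0}
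 u(t,x)=[1-q(t,x)]\,u(t,a(t))+O(\cE),\qquad x\in D_t .
\end{equation}
Let $\chi=\int_V^\infty w(z)\dd z$, and define
\[
 Z(t)=\int\chi\mu_t\dd x=1-o(1),\qquad\bar u(t)=\frac1{Z(t)}\int u\chi\mu_t\dd x .
\]
We have $\int q\chi\mu_t=O(\cE)$. Indeed, $q=0$ on $\cA_t$. On $\{v\le V\le2v\}$ we have
$q\le2\e^{2v/\sigma^2}R$ and $\mu_t\le C\sigma^{-d}\e^{-v/\sigma^2}$. On the shell,
$q\mu_t\le C\sigma^{-d}R$. Averaging~\eqref{eq:shape0} thus gives
$\bar u(t)=u(t,a(t))+O(\cE)$, and
\begin{equation}\label{eq:shape}
 u-\bar u=-q\,\bar u+O(\cE).
\end{equation}

\medskip\noindent\emph{Step 2: an equation for $\bar u$.}
On the support of $\chi$, the function $u$ is a weak solution of $\cL u=0$, and $\mu$
solves the forward equation with drift $b$. Hence $(\int u\chi\mu)'=\int uj$ and
$Z'=\int j$, where
\[
 j=\mu\,\bigl(\partial_t\chi+b\cdot\nabla\chi-\tfrac{\sigma^2}2\Delta\chi\bigr)
 -\sigma^2\nabla\chi\cdot\nabla\mu
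\]
is supported in the shell. Lemma~\ref{lem:mu} gives
$\sigma^2\nabla\mu=-\mu[\nabla V+O(\sigma^2)]$, and our choice of $w$ gives
$\sigma^2|w'|\le C\sigma w+O(\sigma^\infty)$. With~\eqref{eq:HJV} we obtain
\[
 j=-\mu\,\bigl([1+O(\sigma)]\tfrac12|\nabla V|^2w(V)+O(\sigma^\infty)\bigr).
\]
In particular, $\cE\int|j|=O(\sigma^\infty)R$. By Propositions~\ref{prop:good}
and~\ref{prop:q}, we have $q\mu\le C\sigma^{-d}R$ on the shell, and the points which are
not good contribute $O(\sigma^\infty)R$ both to $\int qj$ and to $\rho$.
From~\eqref{eq:shape} we conclude that
\[
 \bar u'=\frac1Z\int(u-\bar u)\,j\dd x=[1+o(1)]\,\rho\,\bar u+O(\sigma^\infty)R .
\]
Step~1 shows that $\bar u(T-2K)=1-o(1)$. Since $\rho\le\e^{-v/\sigma^2}$, we also have
$\Lambda(T-2K,T)=o(1)$. Integrating and using~\eqref{eq:intR}, we find
$\bar u(s)=\e^{-\Lambda(s,T)}+o(1)$. Thus
\begin{equation}\label{eq:block}
 \P_{s,x}\{\tau>T\}=[1-q(s,x)]\,\e^{-\Lambda(s,T)}+o(1),\qquad x\in D_s .
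\end{equation}
By (H3), $q(s,x)=o(1)$ when $x$ is at distance at least $c$ from $\partial D_s$. If
$T-s\le2K$, then $\Lambda=o(1)$, and from such points the survival probability is
$1-o(1)$.

\medskip\noindent\emph{Step 3: long intervals.}
Cut an arbitrary interval $[s,T]$ into blocks with $\Lambda=1$ and a last block with
$\Lambda\le1$. From any point, a block is survived with probability at most
$\e^{-\Lambda}+o(1)$. From the core, or from the initial point, it is survived with
probability at least $\e^{-\Lambda}-o(1)$. By Lemma~\ref{lem:mix}(ii), the probability of
surviving a full block and ending outside the core is $o(1)$. Multiplying these
bounds proves~\eqref{eq:main}.

\medskip\noindent\emph{Step 4: the transition time.}
Take $\ell$ so small that the collar does not meet $\mathcal B$, and kill the process
at $\tau_+$. Lemma~\ref{lem:mix} keeps its proof, and the new committor is at most $q$.
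In the collar, $\cL\bar\Phi(\phi/\sigma)=O(\sigma)$, and the mean exit time is
$O(\log\sigma^{-1})$ by~\eqref{eq:log}. From $\Sigma\cap G_1$, the process therefore
reaches each of the levels $\phi=\pm\ell$ first with probability $\frac12+o(1)$, staying
away from $\partial G$. It then follows an orbit to $\cA$ or to $\mathcal B$. So
Lemma~\ref{lem:collar} and Proposition~\ref{prop:q} hold with $\beta/2$ in place of
$\beta$, and Steps 1 to 3 apply unchanged. \qed

\section{Quasi-periodic forcing}\label{sec:qp}

\begin{proof}[Proof of Theorem~\ref{thm:qp}]
The function $V$ is smooth in $(\theta,x)$ by the Hadamard--Perron theorem, and $\phi$ is
$C^2$ in $(\theta,x)$ by the last paragraph of the appendix. All points with
$S\le S_*+\delta$ are good. The implicit function theorem, applied to $\cJ$ using
Lemma~\ref{lem:stab}, shows that $S$ is $C^2$ on $\{S<S_*+\delta\}$, where $\alpha\beta$ is
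continuous and positive. Laplace's method around $\Gamma$ gives the asymptotics of
$\bar\rho$.

The arc $\Gamma$ crosses each level $\{V=z\}$ transversally, at a point with phase
$\theta_z$. At that point, $S$ has a non-degenerate minimum on the level. Since
$\nabla_xV\ne0$, the phase $\theta$ is part of a coordinate system on the level. At
distance $r$ from the minimum, replacing $S-S_*$ by its quadratic approximation
changes $\e^{-(S-S_*)/\sigma^2}$ by $o(1)\e^{-cr^2/\sigma^2}$. Integrating out the other
coordinates gives
\begin{equation}\label{eq:gauss}
 \frac{\rho(\theta)}{\bar\rho}=\int g_z(\theta-\theta_z)\,\nu(\mathrm dz)
 +o(1)\Bigl[1+\int\tilde g(\theta-\theta_z)\,\nu(\mathrm dz)\Bigr].
\end{equation}
Here $\nu$ is a probability measure, and $g_z,\tilde g$ are periodised centred Gaussian
densities with covariances between $c\sigma^2$ and $C\sigma^2$.

\smallskip\emph{(a) implies (b).}
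Let $g$ be one of these densities and let $T\ge T_\sigma=\e^{S_*/2\sigma^2}$. Expanding in
Fourier series,
\[
 \Bigl|\frac1T\int_0^Tg(\theta+\omega t)\dd t-1\Bigr|
 \le\sum_{k\ne0}\e^{-c\sigma^2|k|^2}\min\Bigl\{1,\frac1{T|k\cdot\omega|}\Bigr\}.
\]
The terms with $|k\cdot\omega|>T_\sigma^{-1/2}$ sum to $O(\sigma^{-N}T_\sigma^{-1/2})$.
Consider the remaining vectors together with $0$. A non-zero difference $k$ of two of
them satisfies $|k\cdot\omega|\le2T_\sigma^{-1/2}$. By (a), they are thus separated by
$n_\sigma/\sigma$, where $n_\sigma\to\infty$. Their contribution is at most
$C\sum_{i\ge1}i^N\e^{-cn_\sigma^2i^2}=o(1)$. By~\eqref{eq:gauss},
$\Lambda(0,T)=[1+o(1)]\bar\rho T$ uniformly in $\theta$ and $T\ge T_\sigma$.
Theorem~\ref{thm:main} gives (b).

\smallskip\emph{(b) implies (c).}
By Theorem~\ref{thm:main}, either of (b) and (c) forces $\Lambda(0,C/\bar\rho)\ge1$ for
all $\theta$. Shifting the phase, we get $\Lambda(0,nC/\bar\rho)\ge n$ for all $n$. So
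$\bar\rho\tau$ has a uniform exponential tail, and (b) implies (c). It also follows that,
under (c),
\[
 \E^\theta[\tau]=\mathcal T(\theta)+o(1/\bar\rho),\qquad
 \mathcal T(\theta)=\int_0^\infty\e^{-\Lambda(0,t)}\dd t .
\]

\emph{(c) implies (a).}
Suppose that $|k\cdot\omega|\le\e^{-\eta|k|^2}$ for some $\eta>0$ and infinitely many $k$.
For each such $k$, choose $\sigma^2=2S_*/(\eta|k|^2)$, so that
$|k\cdot\omega|\le\e^{-2S_*/\sigma^2}$. The phases $\theta_z$ lie on a bounded segment
in direction $\omega$, so $k\cdot\theta_z$ is constant up to $o(1)$. Since $\sigma|k|$ is
constant, \eqref{eq:gauss} shows that the Fourier coefficient of $\rho$ satisfies
$|\hat\rho(k)|\ge c\bar\rho$.

On the other hand, $\omega\cdot\nabla_\theta\mathcal T=\rho\mathcal T-1$ in the weak sense,
whence
\[
 2\pi\mathrm i\,(k\cdot\omega)\,\hat{\mathcal T}(k)=\widehat{\rho\mathcal T}(k).
\]
Under (c), $\bar\rho\mathcal T\to1$ uniformly. The left-hand side then tends to zero, while
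the right-hand side equals $\hat\rho(k)/\bar\rho+o(1)$. This is a contradiction.
\end{proof}

\section{Active Brownian particles}\label{sec:abp}

We now prove Theorem~\ref{thm:abp}. Extend $\theta$ to a stationary process on $\R$.

\subsection{The variational problem}

Let $e_t$ be any continuous function with $|e_t|\le1$, and let $b=F+\kappa e_t$. For small
$\kappa$, the three equilibria continue to orbits within distance $O(\kappa)$. The local
stable manifold of the saddle persists by the Hadamard--Perron theorem. Pulling it back
for a bounded time gives $\Sigma_t$. Thus (H1)--(H4) and the assumptions on $\tau_+$ hold
with data independent of $e$, and Theorem~\ref{thm:main} applies conditionally on
$\theta$.

To a good point at time $0$ we attach its \emph{full path}: the $V$-characteristic for
$t\le0$, followed by $\gamma^0$. This path has action $S$, lies in $\cN_-$ for $t\le-C$,
and lies in $\cN_0$ for $t\ge C$. It therefore belongs to $\cX$. Its momentum is
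Lipschitz on each half-line and satisfies
$c\,\e^{-C|t|}\le|p_t|\le C\e^{-c|t|}$.

The integrand defining $S_*$ is the minimum of $\frac12|\dot\gamma-F-\kappa e|^2$ over
$|e|\le1$. So $S\ge S_*$ at good points, and then $\bar S\ge S_*$ at all times by the
descent in the proof of Lemma~\ref{lem:count}. Conversely, take $\gamma\in\cX$ and a
continuous $e$ for which $p\in L^2$. By hyperbolicity, $\gamma$ approaches $a$ as
$t\to-\infty$ and $\Sigma$ as $t\to\infty$. By~\eqref{eq:cut}, it follows that $S_*$ is
the infimum of $\bar S$ over all times and all $e$. In particular $S_*\ge3v$.

If $S(0,x)\le S_*+\epsilon$ with $\epsilon\le\delta$, the point is good. By
Lemma~\ref{lem:stab}(ii), the jump of $p$ at $0$ is $O(\sqrt\epsilon)$. As $\epsilon\to0$,
full paths and their momenta converge locally uniformly along subsequences, and the
forcings converge weakly. A limit satisfies $\gamma\in\cX$, $\dot\gamma=F+\kappa e+p$ with
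$|e|\le1$, and $\frac12\int|p|^2=S_*$. Therefore
\begin{equation}\label{eq:limit}
 \gamma\in\cM,\qquad|p_t|=(|\dot\gamma-F(\gamma)|-\kappa)_+\le C\e^{-c|t|}.
\end{equation}
So $\cM\ne\emptyset$ and $c_*<\infty$.

For any $\gamma\in\cM$, the Euler--Lagrange equations are
\begin{equation}\label{eq:EL}
 \dot\gamma=F(\gamma)+\kappa e(\theta^*)+p,\qquad\dot p=-DF^\top p,\qquad
 e(\theta^*)=p/|p| .
\end{equation}
Hence $p$ never vanishes and $\dot\theta^*$ is bounded. Since $\int|p|^2=2S_*$, we have
$|p|\le C$, which implies $c_*>0$. By hyperbolicity, $p$ decays exponentially at both
ends.

\subsection{Upper bound on the rate}

We claim that
\begin{equation}\label{eq:up}
 \E[\rho(0)]\le\exp\{-S_*/\sigma^2-(c_*-o(1))/\sigma\}.
\end{equation}
We have $\rho(0)\le\sigma^{-C}\sup_x\e^{-S(0,x)/\sigma^2}$, so only points with
$S(0,x)\le S_*+\sqrt\sigma$ matter. Let $\gamma$ be the full path of such a point. The
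idea is that $\gamma$ would be cheaper if the direction $e_t=e(\theta_t)$ did not
fluctuate.

Fix a large $M$; constants may now depend on $M$. Divide $[-M,0]$ and $[0,M]$ into
intervals $B$ of equal length $h$ of order $\sigma^{3/4}$. Let $p_B$ be the momentum at the
midpoint of $B$ and let $\bar e_B$ be the mean of $e_t$ over $B$. Put
\[
 z_B=h(1-|\bar e_B|)=\min_\vartheta\int_B[1-\cos(\theta_t-\vartheta)]\dd t,
 \qquad z=\sum_Bz_B\le2M .
\]
For $0<\lambda\le1$, replace $e$ on $B$ by
$e'=\bar e_B+\lambda(1-|\bar e_B|)\,p_B/|p_B|$, which has norm at most one. Let
$g=\kappa(e'-e)$. Let $y_t=\int_{-M}^tg$ on $[-M,M]$, and let $y$ return linearly to zero on
$[M,M+1]$. Since $\int_B|e-\bar e_B|^2\le2z_B$, we have
\[
 \|g\|_{L^1}\le C\sqrt z,\qquad\|y\|_\infty\le C(h+\lambda z),\qquad|y_0|\le Cz .
\]
The path $\gamma+y$ belongs to $\cX$, so its action with forcing $e'$ is at least $S_*$.
That action equals
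\[
 S(0,x)+\int p\cdot(\dot y-DF\,y)-\int p\cdot g+O(\|y\|_\infty^2).
\]
The first integral comes only from the jump of $p$ at $0$, and is $O(\sigma^{1/4}z)$. The
second equals $\lambda\kappa\sum|p_B|z_B+O(h\sqrt z)$. Using
$h\sqrt z\le\sigma^{1/4}z+C\sigma^{5/4}$, we get
\[
 S(0,x)-S_*\ge\lambda\kappa\sum_B|p_B|z_B-C(\lambda^2z^2+\sigma^{1/4}z+\sigma^{5/4}).
\]
Taking for $\lambda$ a small constant shows that $z\le C\sqrt\sigma$. Taking $\lambda=1$ then
gives
\begin{equation}\label{eq:gain}
 S(0,x)\ge S_*+[1-o(1)]\,\kappa\sum_B|p_B|z_B-C\sigma^{5/4}.
\end{equation}
Let $\eta>0$. By the compactness leading to~\eqref{eq:limit}, there is a fixed finite
family of limits with the following property. For small $\sigma$, $|p|$ is within a factor
$1\pm\eta$ on $[-M,M]$ of its value for one member of the family. It therefore suffices
to treat deterministic coefficients in~\eqref{eq:gain}.

The $z_B$ are independent, because each depends only on the increments of $\theta$ in $B$.
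For $\xi>0$, the lowest eigenvalue of
$-\frac{\varrho^2}2\partial_\theta^2+\xi\sigma^{-2}(1-\cos\theta)$ on the circle is
$[1+o(1)]\varrho\sqrt\xi/(2\sigma)$, by the harmonic approximation. All $\vartheta$ within
$\sigma^2$ of the minimiser give $z_B$ up to an error $\sigma^2$. Averaging over $\vartheta$
and using the Feynman--Kac formula thus yields
\[
 \E\bigl[\e^{-\xi z_B/\sigma^2}\bigr]\le C\sigma^{-2}
 \exp\bigl\{-[1-o(1)]\,h\varrho\sqrt\xi/(2\sigma)\bigr\}.
\]
Multiply over the $O(\sigma^{-3/4})$ intervals. The factors $C\sigma^{-2}$ contribute
$\e^{o(1/\sigma)}$, and the exponents form a Riemann sum for
$\frac{\varrho\sqrt\kappa}{2\sigma}\int_{-M}^M|p|^{1/2}$. Letting $\eta\to0$ and then
$M\to\infty$, with the tail bound in~\eqref{eq:limit}, proves~\eqref{eq:up}.

Theorem~\ref{thm:main} and stationarity give $\P\{\tau_+\le T\}\le T\,\E[\rho(0)]+o(1)$.
This proves the lower bounds on $\tau_+$ and $\E[\tau_+]$.

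\subsection{Lower bound on the rate}

Fix $\gamma\in\cM$, with $p$ and $\theta^*$ as in~\eqref{eq:EL}. Put
$c_\gamma=\frac{\varrho\sqrt\kappa}2\int|p|^{1/2}$ and $M=(\log\sigma)^2$. For
$|t|\ge M/2$ we have $p_t=O(\sigma^\infty)$.

We first turn $\gamma$ into a path $\gamma'$ on $[-M,M]$ from $a(-M)$ to the vicinity of
$x_+$. Start at $a(-M)$ and solve $\dot x=F(x)+\kappa e(\theta^*)+p$. By contraction near
$x_-$, this solution is $O(\sigma^\infty)$-close to $\gamma$ just before time $-M/2$, and we
join it to $\gamma$. Just after time $M/2$, displace the path by $\e^{-cM}$, with $c$ small,
in the unstable direction leading to $x_+$. Continuing with the same equation, it leaves
the saddle and is $O(\kappa)$-close to $x_+$ at time $M$. With forcing $e(\theta^*)$, the
momentum of $\gamma'$ is $p+O(\sigma^\infty)$.

Now use the true forcing. Put $Y=\theta-\theta^*$ and $g=\kappa[e(\theta)-e(\theta^*)]$, and
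solve $\dot y=-y+g$ with $y_{-M}=0$. Since $|y|\le2\kappa$, the path $\gamma'+y$ runs from $a$
to $\cN_+$. Its action is
\[
 S_*+\int p\cdot(\dot y-DF\,y)-\int p\cdot g+O\Bigl(\int|y|^2\Bigr)+O(\sigma^\infty).
\]
The first integral is $O(\sigma^\infty)$ by~\eqref{eq:EL}, and
$-p\cdot g=\kappa|p|(1-\cos Y)$. By~\eqref{eq:cut} and Lemma~\ref{lem:count},
\begin{equation}\label{eq:trial}
 \Lambda(-M-C,M+C)\ge\sigma^C\e^{-(S_*+\Xi)/\sigma^2},\qquad
 \Xi=\int_{-M}^M\bigl[\tfrac\kappa2|p|Y^2+C|y|^2\bigr]\dd t .
\end{equation}

Condition on the past at time $-M$, and represent the angle so that $|Y_{-M}|\le\pi$. Let
$\mathbb Q$ be the law under which
\[
 \mathrm dY_t=-\frac{k_t}\sigma Y_t\dd t+\varrho\dd B_t,\qquad
 k_t=\varrho\sqrt{\kappa|p_t|}+M^{-2}.
\]
Since $|\dot k|\le Ck$ and $\sigma/k\le\sigma M^2\to0$,
\[
 \E_{\mathbb Q}[Y_t^2]\le[1+o(1)]\frac{\varrho^2\sigma}{2k_t}
 +\pi^2\exp\Bigl\{-\frac2\sigma\int_{-M}^tk\Bigr\}.
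\]
As $k_{-M}\to0$ and $\int k\to2c_\gamma$, it follows that
\[
 \frac1{2\varrho^2}\,\E_{\mathbb Q}\int\Bigl(\frac{kY}\sigma-\dot\theta^*\Bigr)^2
 \le\frac{c_\gamma+o(1)}{2\sigma},\qquad
 \frac1{\sigma^2}\,\E_{\mathbb Q}\int\frac\kappa2|p|Y^2\le\frac{c_\gamma+o(1)}{2\sigma}.
\]
The first quantity is the relative entropy of $\mathbb Q$ with respect to the true law.
The function $g$ is linear in $Y$ up to $O(Y^2)$, and $Y$ is Gaussian with correlation time
at most $\sigma M^2$. Hence $\E_{\mathbb Q}|y_t|^2\le C\sigma^2M^4$, and the term in $|y|^2$
adds only $O(M^5)$ to $\E_{\mathbb Q}[\Xi]/\sigma^2$. Jensen's inequality gives
\[
 \E\bigl[\e^{-\Xi/\sigma^2}\bigm|\theta_t,\ t\le-M\bigr]\ge\e^{-(c_\gamma+o(1))/\sigma}.
\]
The variable $\Xi$ depends only on $\theta|_{[-M,M]}$. Apply~\eqref{eq:trial} on $n$
consecutive windows of length $2M+2C$, conditioning successively. By
Theorem~\ref{thm:main},
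\[
 \P\{\tau_+>n(2M+2C)\}\le2\bigl(1-\e^{-S_*/\sigma^2-(c_\gamma+o(1))/\sigma}\bigr)^n .
\]
Summing over $n$ and optimising over $\gamma\in\cM$ bounds $\E[\tau_+]$ from above. Markov's
inequality gives the bound in probability. This proves Theorem~\ref{thm:abp}. \qed

\appendix

\section{Proof of Proposition~\ref{prop:phi}}

We solve~\eqref{eq:HJphi} backwards from $\phi(T,\cdot)=\psi(T,\cdot)$, with bounds
independent of $T$. Put $\xi=\nabla\phi$, $M=\nabla^2\phi$ and $\Gamma=Db-\xi\xi^\top$. The
characteristic system is
\begin{equation}\label{eq:char}
\begin{gathered}
 \dot x=b-\phi\xi,\qquad\dot\phi=-\tfrac12|\xi|^2\phi,\qquad
 \dot\xi=-Db^\top\xi+\tfrac12|\xi|^2\xi,\\
 \dot M=-\Gamma^\top M-M\Gamma+\tfrac12|\xi|^2M+\phi M^2-\xi\cdot D^2b .
\end{gathered}
\end{equation}
Variations of $x$ evolve by the matrix $\Gamma-\phi M$.

\medskip\noindent\emph{Step 1: the system on $\Sigma$.}
Here $\phi=0$ and $\xi=kn$ with $k>0$. Let $E=\exp\{\frac12\int_s^tk^2\}$. Then
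$\xi_t=EJ_{t,s}^{-\top}\xi_s$, so $E=\lambda^\perp_{t,s}k_t/k_s$. Integrating
$\frac{\mathrm d}{\mathrm dt}E^{-2}=-k_t^2E^{-2}$ gives
\[
 k_s^{-2}=(\lambda^\perp_{T,s})^{-2}k_T^{-2}+\int_s^T(\lambda^\perp_{r,s})^{-2}\dd r .
\]
Hence $c\le k\le C$ at all times before $T$, and $E$ is comparable to $\lambda^\perp_{t,s}$.

Let $Y=Y_{t,s}$ be the propagator of $\Gamma$. It equals $J_{t,s}$ on tangent vectors, and
$\xi_t\cdot Yy=E^{-1}\xi_s\cdot y$ for every $y$. Iterating~\eqref{eq:nh} gives
$\max\{1,\lambda^\parallel_{t,s}\}\le C\e^{-c(t-s)}(\lambda^\perp_{t,s})^{1/2}$. The block
triangular form of $Y$ therefore yields
\begin{equation}\label{eq:Y}
 \|Y\|\le C\Bigl(1+\lambda^\parallel_{t,s}
 +\int_s^t\frac{\lambda^\parallel_{t,r}}{\lambda^\perp_{r,s}}\dd r\Bigr)
 \le C(1+t-s)\,\e^{-c(t-s)}(\lambda^\perp_{t,s})^{1/2}.
\end{equation}
We can thus fix $T_1$ such that, when $t-s=T_1$,
\begin{equation}\label{eq:contr}
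 E^{-1}\|Y\|^2\le\tfrac14,\qquad|n_t\cdot Yy|\le\tfrac14|y| .
\end{equation}
On $\Sigma$, the equation for $M$ is linear. For $t-s\le T_1$ it gives
$M_s=E^{-1}Y^\top M_tY+M^0$, where $M^0$ does not depend on $M_t$ and $\|M^0\|\le C(T_1)$.

\medskip\noindent\emph{Step 2: one time step.}
Let $N_t(r)$ be the $r$-neighbourhood of $\Sigma_t$. Suppose that $f=\phi(t,\cdot)$ has been
constructed on $N_t(r)$, with the sign of $\psi$ and $\|\nabla^2f\|\le M_*$. We choose $M_*$
large and then $r$ small; the constants in $O(r)$ may depend on $M_*$ and $T_1$.

Let $s\in[t-T_1,t]$ and $z\in\Sigma_s$, and let $z'\in\Sigma_t$ be the image of $z$ under the
flow. For $y\in N_t(r)$ with $|y-z'|=O(r)$, solve~\eqref{eq:char} backwards from
$(y,f(y),\nabla f(y),\nabla^2f(y))$. The solution is within $O(r)$ of the one with data
$(z',0,\nabla f(z'),\nabla^2f(y))$, to which Step~1 applies. The map $y\mapsto x_s$ therefore
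sends $z'$ to $z$ and has derivative $Y^{-1}+O(r)$. It is injective on convex sets, and the
image of the ball $B(z',r)$ contains $B(z,cr)$.

If $s=t-T_1$, more is true. By (H1), $z'$ is at distance at least $c$ from $\partial G$. So
$N_t(r)$ contains the convex slab
\[
 |y-z'|\le(\|Y\|+1)r,\qquad|n_t\cdot(y-z')|\le r/2 .
\]
By~\eqref{eq:contr} and the contraction principle, the image of this slab contains
$B(z,r)$. In both cases, the preimages obtained from different base points $z$ are joined by
a segment in $N_t(r)$ of length $O(r)$, so they agree.

The method of characteristics thus defines $\phi(s,\cdot)$ on $N_s(cr)$, with bounded Hessian
and the sign of $\psi$. For $s=t-T_1$ it is defined on all of $N_s(r)$, and
\[
 \|\nabla^2\phi(s,\cdot)\|\le\tfrac14M_*+C(T_1)+O(r)\le M_* .
\]
The construction can therefore be iterated indefinitely.

\medskip\noindent\emph{Step 3: passage to the limit.}
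Over a full step, $M_s$ is a Lipschitz function of $(y,f,\nabla f)$, and its Lipschitz
constant with respect to $\nabla^2f$ is at most $\frac14+O(r)$. The moduli of continuity
$\varpi_s$ of the Hessians thus satisfy
\[
 \varpi_{t-T_1}(\eta)\le\tfrac12\varpi_t(C\eta)+C\eta .
\]
After $n$ or more steps, $\varpi(\eta)\le2^{1-n}M_*+C^n\eta$. At intermediate times the same
bound holds up to constants. By the Arzel\`a--Ascoli theorem, a subsequence converges as
$T\to\infty$, together with its first two $x$-derivatives. The limit has all the stated
properties.

\medskip\noindent\emph{Dependence on the phase.}
In the setting of Theorem~\ref{thm:qp}, treat $\theta$ as an additional coordinate with zero
drift and no noise. Let $\xi$ and $M$ be the full gradient and Hessian, and let $\Pi$ be the
projection on the $x$-coordinates. In~\eqref{eq:char}, the terms $|\xi|^2$, $\phi\xi$,
$\xi\xi^\top$ and $M^2$ become $|\Pi\xi|^2$, $\phi\Pi\xi$, $(\Pi\xi)\xi^\top$ and $M\Pi M$. On
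$\Sigma$, $k=|\Pi\xi|$ is unchanged, and it is comparable to $|\xi|$ because
$|\nabla_x\psi|\ge c$. The extended propagator is bounded by
$C(1+\|Y_{t,s}\|+\int_s^t\|Y_{t,r}\|\dd r)$. This only adds a factor $1+t-s$
in~\eqref{eq:Y}. The three steps apply as before, and show that $\phi$ is $C^2$ in
$(\theta,x)$. \qed

\end{document}
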